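\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\Xreg}{X_{\rm reg}}
\newcommand{\head}[1]{\par\bigskip\noindent{\bf #1}\ }
\newcommand{\pf}{\par\bigskip\noindent{\em Proof.}\ }
\title{Gorenstein Liaison through Nonsingular Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that Rao's classification of space curves holds for nonsingular curves
in every projective space, without ever leaving the class of nonsingular curves.
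Two nonsingular curves in $\PP^N$ have the same Rao module, up to shift, if and
only if they are joined by an even number of Gorenstein links in which every
intermediate curve is nonsingular and irreducible, and consecutive curves meet
transversally. In particular, every nonsingular arithmetically Cohen--Macaulay
curve is joined to a line in this way. We also show that the corresponding
statement for varieties of higher dimension fails in every codimension $\ge 3$.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

By a theorem of Rao \cite{R}, the even liaison class of a curve $C$ in $\PP^3$ is
determined by the module $M_C = H^1_*(\cI_C)$, taken up to shift. In higher
codimension complete intersections are too scarce for such a theorem, and one
links instead by arithmetically Gorenstein (AG) schemes \cite{S}, \cite{KMMNP},
\cite{M}. Two questions have guided the study of this relation for curves
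\cite{H}. Is every arithmetically Cohen--Macaulay (ACM) curve glicci, that is, in
the Gorenstein liaison class of a complete intersection? More generally, does
$M_C$ determine the even class of $C$? Casanellas, Drozd and Hartshorne
\cite{CDH} translated these into questions about ACM sheaves on an AG threefold
containing the curves, and answered both for curves on a nonsingular quadric
threefold. Using their method, Somasundaram \cite{So} has recently shown that
every ACM curve is glicci.

Liaison began as a way of passing from one nonsingular curve to another, and it
is natural to ask for a theory in which this is all that happens. For a link by a
complete intersection, Bertini's theorem shows that a general residual curve is
nonsingular \cite[\S4]{PS}. But the AG curves containing a given curve do not
form a linear system, and the links needed to reach a prescribed curve are very
special. So even when two nonsingular curves are known to be in the same class,
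one has no control over the curves that lie between them.

Our main result $(6.1)$ gives both the classification and this control. {\em Two
nonsingular curves in $\PP^N$, $N \ge 3$, have isomorphic Rao modules up to shift
if and only if they are joined by an even number of Gorenstein links through
irreducible nonsingular curves, each meeting the next transversally.} The ground
field is algebraically closed, of any characteristic.

The requirement of nonsingularity is a real constraint. We show $(7.1)$ that if
$n \ge 4$ and $2n > N$, the only $n$-dimensional varieties in $\PP^N$ that can be
reached from a complete intersection through nonsingular varieties are the
complete intersections. This gives, in every codimension $\ge 3$, a nonsingular
glicci variety for which singular varieties cannot be avoided. We are not able to
decide what happens for surfaces and threefolds.

The proof of the main theorem starts from \cite[3.4]{CDH}, which removes a rank
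$2$ ACM subsheaf from an $\cN$-type resolution by Gorenstein links. This
operation preserves nonsingularity when all the sheaves are locally free. We
therefore need a complete intersection threefold $X$ with two properties that
work against each other. The curves must lie in the nonsingular part of $X$. At
the same time $X$ must contain a surface on which they are linearly equivalent to
a combination of AG curves, and such a surface forces $X$ to be singular. We find
an $X$ with ordinary double points for which both hold, and we show that the
linear equivalence gives a relation in the Grothendieck group of locally free
sheaves. A theorem of Thomason \cite{T} then converts this relation into a chain
of links.

\S1 defines nonsingular links. In \S2 we prove nonsingular versions of the
codimension two Rao correspondence and of \cite[3.4]{CDH}, and in \S3 we deduce a
criterion in the Grothendieck group of $X$. The threefold is constructed in \S4,
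and the class of the curve is computed in \S5. \S6 contains the main theorem, and
\S7 the results in higher dimension.

\section{Nonsingular links}

We work over an algebraically closed field $k$, and use the terminology of
\cite{CDH}. In particular a sheaf is {\em dissoci\'e} if it is a direct sum of
sheaves $\cO(a)$. A {\em bundle} is a locally free sheaf of finite rank, and it
is {\em orientable} if its determinant is some $\cO(a)$. A nonsingular curve need
not be connected. If two curves have no common component and their union is AG,
then they are $G$-linked, and their Rao modules are dual up to shift
\cite[\S\S5.2, 5.3]{M}.

\head{Definition 1.1.} Nonsingular curves $C,D \subseteq \PP^N$ are {\em
nonsingularly linked} if the scheme $C \cap D$ is finite and reduced, and $C \cup
D$ is AG. For irreducible nonsingular curves we write $C \approx C'$ if they are
joined by an even number of nonsingular links through irreducible curves.

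\bigskip
We need only the following form of Bertini's theorem, which is valid in every
characteristic.

\head{Lemma 1.2.} {\em Let $\cV$ be a bundle on a nonsingular variety $Z$, and
let $\Sigma$ be a locally closed subvariety of its total space, smooth over $Z$
and of codimension $c$. Let $s$ vary in a finite-dimensional affine space of
sections that maps onto $\cV/\fm_x^2\cV$ for every closed point $x$. Then for
general $s$ the scheme $s^{-1}(\Sigma)$ is empty or nonsingular of codimension
$c$.}

\pf To meet $\Sigma$ over a given point imposes $c$ conditions on $s$. To do so
non-transversally imposes $\max(0,\dim Z - c + 1)$ more. The total exceeds
$\dim Z$.

\bigskip
If $\cF$ is a coherent sheaf on $\PP^N$ and $\cF(-1)$ is generated by global
sections, then $H^0(\cF)$ maps onto each $\cF/\fm_x^2\cF$, and onto the sum of
the fibers at any two distinct points. This is how the hypothesis will usually be
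met.

\head{Lemma 1.3.}
\begin{itemize}
\item[a)] {\em Let $X$ be $\PP^N$, $N \ge 3$, or a complete intersection
threefold with finitely many singular points. Every nonsingular curve $C
\subseteq \Xreg$ lies on a nonsingular surface $T \subseteq \Xreg$ that is a
complete intersection in $X$. We may choose $T$ not to contain a given
irreducible curve that is not a component of $C$.}
\item[b)] {\em Let $C,C'$ be nonsingular curves, possibly equal, on a nonsingular
complete intersection surface $T$, with $C' \sim C + hH$, where $H$ is the
hyperplane class. Then there is an irreducible curve $D \subseteq T$, missing any
given finite set, that is nonsingularly linked to each of $C,C'$ by a
hypersurface section of $T$.}
\end{itemize}

\noindent{\em Proof.} a) (Cf.\ \cite{KA}.) Cut successively by general
hypersurfaces of large degree containing $C$. Each section is nonsingular off $C$
by $(1.2)$. It is nonsingular along $C$ because the differential of the equation
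is a general section of a globally generated bundle of rank $\ge 2$ on a curve.

b) Take a general member of the very ample system $|pH - C|$, $p \gg 0$. Since
$T$ is projectively normal, $C + D$ and $C' + D$ are hypersurface sections.

\section{Curves and bundles on a threefold}

In this section and the next, $X \subseteq \PP^N$ is a complete intersection
threefold with finitely many singular points. Thus $X$ is normal, integral and
AG.

\head{Definition 2.1.} A bundle $\cN$ on $X$ is {\em admissible} if it is
orientable and $H^2_*(\cN) = 0$. By Serre duality the last condition means
$H^1_*(\cN^{\vee}) = 0$. A curve $C$ {\em belongs to} $\cN$ if $C$ is irreducible
and nonsingular, lies in $\Xreg$, and has a resolution
\[
0 \rightarrow \cL \stackrel{\varphi}{\rightarrow} \cN \rightarrow \cI_C(h)
\rightarrow 0
\]
with $\cL$ dissoci\'e. In that case $H^1_*(\cN) \cong M_C(h)$.

\bigskip
Every irreducible nonsingular curve in $\Xreg$ belongs to an admissible bundle.
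Indeed, it has an $\cN$-type resolution with $\cN$ locally Cohen--Macaulay
\cite[2.5, 2.7]{CDH}. This $\cN$ is locally free on $\Xreg$, and also at the
singular points, where $\cI_C = \cO_X$.

Conversely, let $\cN$ be admissible of rank $m+1 \ge 2$, let $\cL$ be dissoci\'e
of rank $m$, and for $\varphi : \cL \rightarrow \cN$ let $Z(\varphi)$ be the
scheme defined by the maximal minors. If it has codimension $\ge 2$, the cokernel
of $\varphi$ is $\cI_{Z(\varphi)}(h)$, where $h = c_1(\cN) - c_1(\cL)$. There is
an $h_0$ such that $H^0(\cN(-h)) = H^1(\cN(-h)) = 0$ for $h \ge h_0$, and for
such $h$ the scheme $Z(\varphi)$ is non-empty and connected. Matrices of corank
$1$ and of corank $\ge 2$ have codimensions $2$ and $\ge 6$. So by $(1.2)$, if
$b \gg 0$ and $\varphi : \cO(-b)^m \rightarrow \cN$ is general, then $Z(\varphi)$
belongs to $\cN$.

\head{Proposition 2.2.} {\em If $C$ and $C'$ belong to the same admissible bundle
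$\cN$, then $C \approx C'$.}

\pf It is enough to show that for every $b \gg 0$ we have $C \approx Z(\psi)$ for
all $\psi$ in a dense open subset of $\mbox{Hom}(\cO(-b)^m,\cN)$, because the
open sets for $C$ and $C'$ will meet.

Write $C = Z(\varphi)$, where $\varphi$ has columns $s_i \in H^0(\cN(a_i))$ with
$a_1 \le \dots \le a_m$. Take $b > a_m$ so that $\cN(b-1)$ is generated by global
sections and $h + b - a_m \ge h_0$. We first show how to exchange the column
$s_1$ of lowest degree for a column of degree $b$.

Let $s_0 \in H^0(\cN(b))$ be general. The determinant $F$ of $\Phi =
(s_0,s_1,\dots,s_m)$ is the image of $s_0$ in $H^0(\cI_C(h+b))$. As in $(1.3)$ it
defines a nonsingular surface $T \subseteq \Xreg$. Since $F$ vanishes to order
one at every point of $T$, the map $\Phi|_T$ has corank one everywhere. Its
kernel is a line bundle $\cK$, whose embedding has components
\[
\sigma_0 \in H^0(T,\cK^{-1}(-b)), \qquad \sigma_i \in H^0(T,\cK^{-1}(-a_i))
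\]
with no common zero. The maximal minors of $\Phi$ with the column $s_i$ omitted
form a row of the adjoint of $\Phi$. They generate an ideal containing $F$. On
$T$ the adjoint is the product of the column $(\sigma_i)$ with a nowhere
vanishing row. Hence these minors define the divisor of $\sigma_i$ on $T$. In
particular $C$ is the divisor of $\sigma_0$.

Choose general forms $f_0$ of degree $b - a_1 \ge 1$ and $f_j$ of degree $a_j -
a_1 \ge 0$ for $j \ge 2$, and put
\[
\varphi' = (s_2 + f_2s_1,\dots,s_m + f_ms_1,s_0 + f_0s_1).
\]
The same reasoning shows that $Z(\varphi')$ is the divisor on $T$ of
\[
\sigma' = \sigma_1 - f_2\sigma_2 - \dots - f_m\sigma_m - f_0\sigma_0.
\]
Because of the term $f_0\sigma_0$, it is nonsingular off $C$ by $(1.2)$. As the
$\sigma_i$ have no common zero, $\sigma'$ has only finitely many zeros on $C$.
These do not depend on $f_0$, and $d\sigma_0 \ne 0$ at each of them, so
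$d\sigma' \ne 0$ there for general $f_0$. Thus $Z(\varphi')$ is nonsingular. Its
twist is $h + b - a_1 \ge h_0$, so it belongs to $\cN$. Since $Z(\varphi') \sim C
+ (b-a_1)H$ on $T$, we have $C \approx Z(\varphi')$ by $(1.3)$.

After $m$ such exchanges all the columns have degree $b$. The choices made in
these $m$ steps form an affine space $P$. The choices for which all the surfaces
and curves are nonsingular of the right dimension and lie in $\Xreg$ form an open
subset of $P$, which we have just shown is non-empty. The morphism $P \rightarrow
\mbox{Hom}(\cO(-b)^m,\cN)$ giving the final matrix is surjective, as one sees by
taking all the forms $f$ to be zero. So the image of our open subset contains a
dense open set.

\head{Definition 2.3.} For admissible bundles we write $\cN \approx \cN'$ if the
curves belonging to $\cN \oplus \cO^2$ and to $\cN' \oplus \cO^2$ are equivalent
under $\approx$. By $(2.2)$ this is an equivalence relation. It is not affected
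by twisting or by adding dissoci\'e summands, since a curve belonging to $\cN$
also belongs to $\cN(a) \oplus \cL$.

\bigskip
The next result is the nonsingular form of \cite[3.4]{CDH}.

\head{Proposition 2.4.} {\em Let $0 \rightarrow \cE \rightarrow \cN \rightarrow
\cN' \rightarrow 0$ be an exact sequence of admissible bundles, with $\cE$ an
{\em ACM} bundle of rank $2$. Then $\cN \approx \cN'$.}

\pf We may assume $r = \mbox{rank } \cN' \ge 2$. For $b \gg 0$ take a general map
$\varphi : \cO(-b)^{r+1} \rightarrow \cN$, and let $\psi$ be its composite with
$\cN \rightarrow \cN'$. The curve $C = Z(\varphi)$ belongs to $\cN$. Let $D$ be
the scheme defined by the $r \times r$ minors of $\psi$. By $(1.2)$, $\psi$ has
rank $\ge r-1$ everywhere, and $D$ is nonsingular, of codimension two, and
contained in $\Xreg$. It has a resolution
\begin{equation}
\label{eq1}
0 \rightarrow \cN'{}^{\vee} \rightarrow \cO(b)^{r+1} \rightarrow \cI_D(e)
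\rightarrow 0, \qquad e = (r+1)b + c_1(\cN').
\end{equation}
For large $b$ this gives $H^0(\cI_D) = H^1(\cI_D) = 0$, so $D$ is non-empty and
irreducible.

The signed maximal minors of $\psi$ define a map $\kappa : \cO(-e) \rightarrow
\cO(-b)^{r+1}$ with $\psi\kappa = 0$. So $\varphi\kappa$ is a section of
$\cE(e)$. We claim that its scheme of zeros $Y$ is $C \cup D$. Locally we can
split off from $\varphi$ an invertible block of size $r-1$ coming from $\psi$.
What remains is a $3 \times 2$ matrix, made of a row $(x,y)$ with values in
$\cN'$ and a $2 \times 2$ block $B$ with values in $\cE$. Then $D$ is defined by
$(x,y)$, and $Y$ by the entries of $B \cdot (y,-x)^t$.

Off $D$ we may take $(x,y) = (0,1)$, and both $Y$ and $C$ are defined by the
first column of $B$. At a point of $D$ not on $C$, the block $B$ is invertible
and $Y = D$. At a point of $C \cap D$, the block $B$ has rank one, since $x = y =
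0$, $B = 0$ is a condition of codimension $6$. So we may take $B =
\mbox{diag}(1,z)$. Applying $(1.2)$ to the codimension $3$ locus where $\varphi$
and $\psi$ both have corank one, we see that $x,y,z$ are local coordinates on
$X$. The ideals of $C$, $D$ and $Y$ are now $(y,z)$, $(x,y)$ and $(y,xz)$. This
proves the claim, and shows that $C \cap D$ is finite and reduced.

The curve $Y$ is AG, being the zero scheme of a section of an orientable rank $2$
ACM bundle \cite[2.9]{CDH}. So $C$ and $D$ are nonsingularly linked. By $(1.3)$,
$D$ is nonsingularly linked to an irreducible curve $C' \subseteq \Xreg$ by a
complete intersection in $X$. Since \eqref{eq1} is an $\cE$-type resolution, the
mapping cone construction \cite[2.13]{CDH} shows that $C'$ belongs to the sum of
a twist of $\cN'$ and a dissoci\'e sheaf. As $C \approx C'$, we are done.

\section{A criterion in the Grothendieck group}

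\noindent{\bf Definition 3.1.} An orientable ACM bundle $\cE$ on $X$ is {\em
negligible} if $\cN \approx \cN'$ for every exact sequence of admissible bundles
$0 \rightarrow \cE \rightarrow \cN \rightarrow \cN' \rightarrow 0$.

\head{Lemma 3.2.}
\begin{itemize}
\item[a)] {\em Dissoci\'e sheaves and orientable {\em ACM} bundles of rank $2$
are negligible.}
\item[b)] {\em An extension of two negligible bundles is negligible.}
\item[c)] {\em If $\cE \oplus \cF$ and $\cF$ are negligible, so is $\cE$.}
\end{itemize}
{\em In particular, a bundle stably equivalent to a negligible bundle is
negligible.}

\pf a) If $\cE$ is dissoci\'e the sequence splits, because $H^1_*(\cN'{}^{\vee})
= 0$. The rank $2$ case is $(2.4)$.

b) If $\cE_1$ and $\cE/\cE_1$ are negligible, then $\cN/\cE_1$ is admissible and
$\cN \approx \cN/\cE_1 \approx \cN'$.

c) We have $\cN \approx \cN \oplus \cF \approx \cN'$.

\bigskip
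Let $K(X)$ be the Grothendieck group of perfect complexes on $X$. A sheaf has a
class in $K(X)$ if its stalks have finite projective dimension, and we then call
it {\em perfect}.

\head{Definition 3.3.} We denote by $K_G \subseteq K(X)$ the subgroup generated
by the classes of the sheaves $\cO_X(a)$ and $\cO_A(a)$, where $a \in {\mathbb
Z}$ and $A$ runs over the AG curves that are local complete intersections in $X$.
We write $\equiv$ for congruence modulo $K_G$.

We say that $X$ {\em has a grid} if there is a linear space $\Lambda$ of
codimension two such that $X \cap \Lambda$ is a curve contained in $\Xreg$, whose
ideal in $\Lambda$ is generated by $N-3$ products of linear forms.

\bigskip
A curve $A$ as in this definition has a resolution
\begin{equation}
\label{eq2}
0 \rightarrow \cO(-a) \rightarrow \cE_A \rightarrow \cI_A \rightarrow 0
\end{equation}
with $\cE_A$ an orientable ACM sheaf of rank $2$ \cite[2.9]{CDH}. Since $\cO_A$
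is perfect, so is $\cE_A$, and therefore $\cE_A$ is a bundle.

We will use Thomason's theorem \cite[2.1]{T} in the following form. Let
${\mathcal B}$ be a strictly full triangulated subcategory of an essentially
small triangulated category ${\mathcal C}$, and suppose that every object of
${\mathcal C}$ is a direct summand of an object of ${\mathcal B}$. Then an object
of ${\mathcal C}$ lies in ${\mathcal B}$ if and only if its class lies in the
image of $K_0({\mathcal B}) \rightarrow K_0({\mathcal C})$.

\head{Proposition 3.4.} {\em If $X$ has a grid, every orientable {\em ACM} bundle
$\cE$ with $[\cE] \in K_G$ is negligible.}

\pf Let $R$ be the homogeneous coordinate ring of $X$, let ${\mathcal D}$ be the
bounded derived category of finitely generated graded $R$-modules, and let
${\mathcal T}$ be its quotient by the perfect complexes. By Buchweitz's theorem
\cite[4.4.1]{B}, ${\mathcal T}$ is the stable category of graded maximal
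Cohen--Macaulay modules, which we identify with ACM sheaves. Two such sheaves are
isomorphic in ${\mathcal T}$ exactly when they are stably equivalent, and
extensions in ${\mathcal T}$ come from short exact sequences.

Let ${\mathcal P} \subseteq {\mathcal T}$ be the smallest strictly full
subcategory that is closed under extensions and contains $0$ and the modules
$R_{\ell}(a)$, where $R_{\ell}$ is the coordinate ring of a line $\ell \subseteq
X \cap \Lambda$.

\medskip
{\bf Step 1.} ${\mathcal P}$ is triangulated. The coordinate ring $\bar R$ of $X
\cap \Lambda$ is the quotient of $R$ by a regular sequence, so it is zero in
${\mathcal T}$. It is also the quotient of a polynomial ring by a regular
sequence of products of linear forms. Removing one linear factor at a time gives
a filtration of $\bar R$ whose factors are modules $R_{\ell}(a)$. By ordering the
linear forms suitably, we can make any given line $\ell$ occur at the bottom of
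this filtration, or at the top. In the first case the quotient of $\bar R$ by the
bottom term is $R_{\ell}(a)[1]$ in ${\mathcal T}$. In the second, the kernel of
$\bar R \rightarrow R_{\ell}$ is $R_{\ell}[-1]$. Both lie in ${\mathcal P}$.
Hence ${\mathcal P}$ is closed under both shifts, as well as under extensions.

It follows that ${\mathcal P} = {\mathcal P}[-1]$ is also the closure under
extensions of the objects $R_{\ell}(a)[-1]$. By \eqref{eq2} these are the rank
$2$ bundles $\cE_{\ell}(a)$. So by $(3.2)$ every ACM sheaf in ${\mathcal P}$ is a
negligible bundle.

\medskip
{\bf Step 2.} The proposition holds if $[\cE]$ lies in the subgroup $K_H$
generated by the $[\cO(a)]$. Let ${\mathcal A} \subseteq {\mathcal D}$ be the
inverse image of ${\mathcal P}$. The Koszul complex over $R_{\ell} = k[s,t]$
shows that $k(a) \in {\mathcal A}$ for all $a$. So ${\mathcal A}$ contains every
complex with cohomology of finite length. The quotient of ${\mathcal D}$ by these
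complexes is $D^b(\mbox{coh } X)$. Therefore the essential image of ${\mathcal
A}$ in $D^b(\mbox{coh } X)$ is triangulated, and ${\mathcal A}$ is its full
inverse image. Let ${\mathcal B}$ consist of the perfect complexes in this image.
It contains all the $\cO(a)$, so every perfect complex on $X$ is a direct summand
of an object of ${\mathcal B}$ \cite[Theorem 4]{O2}. By Thomason's theorem $\cE
\in {\mathcal B}$. Hence $H^0_*(\cE) \in {\mathcal A}$, and $\cE$ is negligible
by Step 1.

\medskip
{\bf Step 3.} In general, \eqref{eq2} shows that there are direct sums $\cF$ and
$\cF'$ of bundles $\cE_A(a)$ such that $[\cE \oplus \cF'] - [\cF] \in K_H$. Both
$\cF$ and $\cF'$ are negligible. Dualizing the syzygy sequence of $\cF^{\vee}$
gives $0 \rightarrow \cF \rightarrow \cL \rightarrow \cG \rightarrow 0$, with
$\cL$ dissoci\'e and $\cG$ an orientable ACM bundle. In the sequence
\[
0 \rightarrow \cF \rightarrow \cL \oplus \cE \oplus \cF' \rightarrow \cG \oplus
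\cE \oplus \cF' \rightarrow 0
\]
the last term has class in $K_H$, so it is negligible by Step 2. By $(3.2)$ the
middle term is negligible, and then so is $\cE$.

\head{Theorem 3.5.} {\em Suppose $X$ has a grid. If $\cN,\cN'$ are admissible
bundles with $H^1_*(\cN) \cong H^1_*(\cN')$ and $[\cN] \equiv [\cN']$, then $\cN
\approx \cN'$.}

\pf As in \cite[4.7]{CH}, we compare both bundles with one that depends only on
the finite length module $M = H^1_*(\cN)$. Choose a graded free presentation $L_1
\rightarrow L_0 \rightarrow M \rightarrow 0$ over $R$. It gives a sequence $0
\rightarrow \cN_0 \rightarrow \cL_1 \rightarrow \cL_0 \rightarrow 0$, in which
$\cN_0$ is admissible and $H^1_*(\cN_0) = M$. The map $L_0 \rightarrow
H^1_*(\cN)$ defines an extension $0 \rightarrow \cN \rightarrow \cG \rightarrow
\cL_0 \rightarrow 0$. The map $\cL_1 \rightarrow \cL_0$ lifts to $\cG$, and the
lifting restricts to a map $\cN_0 \rightarrow \cN$ that is an isomorphism on
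$H^1_*$. Add a dissoci\'e sheaf $\cL$ to make it surjective on $H^0_*$. We obtain
\[
0 \rightarrow \cE \rightarrow \cN_0 \oplus \cL \rightarrow \cN \rightarrow 0,
\]
and the cohomology sequence shows that $\cE$ is an orientable ACM bundle. In the
same way $\cN'$ gives a bundle $\cE'$, and $[\cE'] \equiv [\cE]$.

Let $\cF$ be the syzygy sheaf of $\cE$. It is an orientable ACM bundle with
$[\cF] \equiv -[\cE]$. By $(3.4)$ both $\cE \oplus \cF$ and $\cE' \oplus \cF$ are
negligible. Adding $\cF$ to the first two terms of each sequence, we find $\cN
\approx \cN_0 \oplus \cF \approx \cN'$.

\section{A ruled surface and a nodal threefold}

Let $\Gamma \subseteq \PP^N$ be a nonsingular curve, not necessarily connected,
with $N \ge 4$. We first join $\Gamma$ by lines to a plane model of itself. By a
{\em double point} of a surface we mean a point with two nonsingular branches
whose tangent planes span a $\PP^4$.

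\head{Proposition 4.1.} {\em There are a $\PP^1$-bundle $\pi : \tilde S
\rightarrow \Gamma$ with sections $\Gamma_0,\Gamma_{\infty}$, and a finite
morphism $\nu : \tilde S \rightarrow \PP^N$ with image $S$, such that}
\begin{itemize}
\item[a)] {\em $\nu$ embeds the fiber over $x$ as a line $F_x$, called a ruling,
and maps $\Gamma_0$ isomorphically to $\Gamma$;}
\item[b)] {\em $\nu$ is unramified, and is an embedding except over finitely many
double points of $S$, none of which is on $\Gamma$, and no two of which are on
the same ruling;}
\item[c)] {\em $\nu$ maps $\Gamma_{\infty}$ birationally to a plane curve
$\bar\Gamma$ with only nodes, and these are the double points of $S$ lying on
$\bar\Gamma$.}
\end{itemize}

\noindent{\em Proof.} Choose a plane $\Pi$, given by a three-dimensional subspace
$U \subseteq k^{N+1}$, that misses $\Gamma$ and misses some tangent line of each
component. The projection $\rho : \Gamma \rightarrow \PP^{N-3}$ from $\Pi$ is
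finite, with finitely many ramification points. Let $\cM$ be a line bundle on
$\Gamma$ so positive that the $1$-jets of its sections at any three distinct
points can be prescribed, and let $\beta \in H^0(\cM) \otimes U$ be general. Let
$\alpha : \cO_{\Gamma}(-1) \rightarrow \cO_{\Gamma}^{N+1}$ be the tautological
map. We take for $\tilde S$ the bundle of lines in $\cO_{\Gamma}(-1) \oplus
\cM^{-1}$, with the sections given by the two summands, and let $\nu$ be given by
$(\alpha,\beta)$. Thus $F_x$ joins $x$ to the point $\beta(x) \in \Pi$.

We trivialize the line bundles locally and denote derivatives by a dot. Each
general position statement below follows by comparing the number of conditions on
$\beta$ with the dimension of the family of points concerned.

The vectors $\beta(x),\dot\beta(x)$ are independent for all $x$, since dependence
is two conditions. So $\nu$ is defined, and is unramified along
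$\Gamma_{\infty}$. It is ramified at $\alpha(x) + t\beta(x)$ only if $\dot\alpha
+ t\dot\beta \in \langle \alpha,\beta \rangle$ at $x$. This forces $x$ to be one
of the ramification points of $\rho$, where $\dot\alpha = c\alpha + u$ with $0
\ne u \in U$. At these finitely many points $u,\beta,\dot\beta$ are independent.
So $\nu$ is unramified.

Next we examine when the rulings of two distinct points $x,x'$ meet.

\medskip
{\bf Case 1.} $\rho(x) \ne \rho(x')$. Then $\alpha(x),\alpha(x')$ are independent
modulo $U$. The rulings meet only if $\beta(x)$ and $\beta(x')$ are the same
point of $\Pi$, and then they meet just at that point. This is two conditions, so
it happens for finitely many pairs. The dependence of
$\beta(x),\dot\beta(x),\dot\beta(x')$ would be a third. Hence the two branches of
$\bar\Gamma$ have distinct tangents, and the two tangent planes span a $\PP^4$.

\medskip
{\bf Case 2.} $\rho(x) = \rho(x')$. These pairs form a family of dimension $\le
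1$. We may suppose $\alpha(x) - \alpha(x') = u \in U$, with $u \ne 0$. The
vectors $u,\beta(x),\beta(x')$ are pairwise independent, since each failure is
two conditions. The rulings meet when the three vectors are dependent. This is
one condition, so it happens for finitely many pairs, and not for a pair of
ramification points of $\rho$. Say $\rho$ is unramified at $x$. The rulings meet
at a single point
\[
\alpha(x) + t\beta(x) = \alpha(x') + t'\beta(x'), \qquad tt' \ne 0,
\]
which is not on $\Pi$ and is neither $x$ nor $x'$. Put $Q = \langle
\alpha(x),\beta(x),\beta(x') \rangle$. The tangent planes span a $\PP^4$ provided
that $\dot\alpha(x) + t\dot\beta(x)$ and $\dot\alpha(x') + t'\dot\beta(x')$ are
independent modulo $Q$. The first vector is not in $Q + U$. As $\dot\beta(x')$
varies, the second runs through a coset of the line $(Q+U)/Q$, and is a multiple
of the first at most once. So dependence would be a second condition, and does
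not occur.

\medskip
Finally, no ruling $F_x$ meets two others. For $x$ moves with one parameter,
while each further ruling meeting $F_x$ adds one parameter and two conditions in
Case 1, and no parameter and one condition in Case 2. All the assertions follow.

\bigskip
For a node $y$ of $\bar\Gamma$, let $Q_y$ be the union of the two rulings through
$y$. It is a plane conic.

\head{Proposition 4.2.} {\em There is a complete intersection threefold $X
\supseteq S$, having a grid, with the following properties.}
\begin{itemize}
\item[a)] {\em The singular points of $X$ form a finite subset of $S$, containing
the double points. None is on $\Gamma$, no two are on the same ruling, and those
on $\bar\Gamma$ are its nodes.}
\item[b)] {\em At each singular point the completed local ring of $X$ is}
\[
k[[u_1,u_2,v_1,v_2]]/(u_1v_1 + u_2v_2).
\]
{\em One branch of $S$ has ideal $(v_1,v_2)$, and the other, if there are two,
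has ideal $(u_1,u_2)$.}
\item[c)] {\em The curves $\bar\Gamma$ and $Q_y$ are local complete intersections
in $X$.}
\end{itemize}

\noindent{\em Proof.} Let $\Lambda$ be a general linear space of codimension two.
It meets $S$ transversally at nonsingular points $z_1,\dots,z_e$. Take $m \ge e$
so large that $\cI_{S \cup \Lambda}(m-1)$ is generated by global sections, and
that every form of degree $m$ on $\Lambda$ vanishing at the $z_j$ is the
restriction of a form vanishing on $S$.

Choose linear forms $L_{ij}$ on $\Lambda$, for $1 \le i \le N-3$ and $1 \le j \le
m$, general subject to $L_{ij}(z_j) = 0$ for $j \le e$. Only these $N-3$ forms
vanish at $z_j$, and choosing the forms one at a time we see that any $N-1$ of
them are independent. So the products $P_i = \prod_j L_{ij}$ define a union of
lines $Z \subseteq \Lambda$. Their Jacobian has rank $N-3$ along $Z$, except at
finitely many points, not on $S$, where it has rank $N-4$. Let $G_i$ be general
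among the forms of degree $m$ that vanish on $S$ and restrict to $P_i$. These
forms make up a coset of $H^0(\cI_{S \cup \Lambda}(m))$. Let $X$ be defined by
$G_1,\dots,G_{N-3}$.

Off $S \cup \Lambda$, the scheme $X$ is nonsingular of dimension three by
$(1.2)$. Hence it is a complete intersection threefold, and $X \cap \Lambda = Z$.
At the singular points of $Z$ the derivatives of the $G_i$ normal to $\Lambda$
are arbitrary, so $X$ is nonsingular along all of $Z$. Thus $X$ has a grid.

On the nonsingular part of $S - \Lambda$, the $G_i$ give a map from
$\cO_S(-m)^{N-3}$ to the conormal bundle of $S$, which has rank $N-2$. The
threefold $X$ is singular exactly where this map drops rank. That is two
conditions at a point, and four at a pair of distinct points. So it does not
happen on $\Gamma$, on $\bar\Gamma$, or on a ruling through a double point. Nor
does it happen twice on one ruling, since such pairs of points form a family of
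dimension three. By $(1.2)$ the degeneracy scheme is finite and reduced, and the
corank is one. At one of its points, $N-4$ of the equations define a nonsingular
fourfold, in which $S$ has local equations $v_1,v_2$. The remaining equation has
the form $u_1v_1 + u_2v_2$, and the degeneracy scheme is defined on $S$ by
$u_1,u_2$. Since it is reduced, $u_1,u_2,v_1,v_2$ are coordinates on the
fourfold.

At a double point we can choose formal coordinates
$u_1,u_2,v_1,v_2,w_1,\dots,w_{N-4}$ on $\PP^N$ so that the two branches have
ideals $(v,w)$ and $(u,w)$. The ideal of $S$ is then minimally generated by the
$w_i$ and the products $u_iv_j$. Since the $G_i$ are general, we may take $w_i =
G_i$ for $i \le N-4$. The last equation becomes $\sum a_{ij}u_iv_j$ in
$k[[u,v]]$, where the constant terms $a_{ij}(0)$ define a general bilinear
pairing between the tangent spaces of the two branches. It is nondegenerate, so
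replacing $v_i$ by $\sum_j a_{ij}v_j$ gives b). This also completes a).

It is enough to check c) at a node $y$ of $\bar\Gamma$. There each of the curves
$\bar\Gamma$, $Q_y$ has one nonsingular branch on each branch of $S$. Our general
pairing is non-zero on the corresponding pair of tangent vectors. Choose the
coordinates so that the two branches of the curve are given by $u_1 = 0$ and by
$v_1 = 0$. Then its ideal in $k[[u,v]]$ is $(u_1,v_1,u_2v_2)$, and in the
equation $\sum a_{ij}u_iv_j$ of $X$ the coefficient $a_{22}$ is a unit. So its
ideal on $X$ is $(u_1,v_1)$.

\section{The class of the curve}

We keep the notation of \S4. On $\tilde S$, the section $\Gamma_0$ is linearly
equivalent to $\Gamma_{\infty}$ plus a combination of fibers. By itself this
gives a relation only in the Grothendieck group of coherent sheaves on $X$. We
now show that there is a relation in $K(X)$. The invariant we use is the boundary
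map of the localization sequence in $K$-theory, in elementary form. Normalizing
rational functions at the singular points is familiar from the theory of
zero-cycles on singular varieties \cite{LW}.

Let $B \subseteq \Gamma$ be the finite set of points $x$ such that $F_x$ contains
a singular point of $X$. By $(4.1)$ and $(4.2)$, the points of $B$ correspond
one-to-one to the branches of $S$ at the singular points of $X$. For $x \notin B$
the line $F_x$ lies in $\Xreg$, so $[\cO_{F_x}(a)] \equiv 0$. Hence, for a line
bundle $\cH$ on $\tilde S$ and an effective divisor $D$ on $\Gamma$ disjoint from
$B$,
\begin{equation}
\label{eq3}
\nu_*\cH \big/ \nu_*\cH(-\pi^*D) \mbox{ is perfect, with class in } K_G.
\end{equation}

\head{Proposition 5.1.} {\em Let $\cH$ be a line bundle on $\tilde S$, let $\cG$
be a coherent sheaf on $X$, and let $i_1,i_2 : \nu_*\cH \rightarrow \cG$ be
injective maps with perfect cokernels. Then $[\mbox{\em coker } i_1] \equiv
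[\mbox{\em coker } i_2]$.}

\pf Let $D_{sg}(X)$ be the quotient of $D^b(\mbox{coh } X)$ by the perfect
complexes, and put $\cF = \nu_*\cH$. An automorphism of $\cF$ in $D_{sg}(X)$ has
the form $g = ts^{-1}$, where $s,t : \cF' \rightarrow \cF$ are morphisms in
$D^b(\mbox{coh } X)$ with perfect cones. Set
\[
\mbox{ind}(g) = [\mbox{cone } t] - [\mbox{cone } s] \in K(X).
\]
Classes of cones add under composition, and two representations of $g$ have a
common refinement. So ind is a well-defined homomorphism. The maps $i_1,i_2$ are
isomorphisms in $D_{sg}(X)$, and we can write $i_1^{-1}i_2 = ts^{-1}$ with $i_1t
= i_2s$. Then
\[
\mbox{ind}(i_1^{-1}i_2) = [\mbox{coker } i_2] - [\mbox{coker } i_1].
\]
So it suffices to show that ind takes its values in $K_G$.

We compute the automorphism group. The category $D_{sg}(X)$ is unchanged if $X$
is replaced by an affine open set containing the singular points
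\cite[1.14]{O1}. It is then the stable category of maximal Cohen--Macaulay
modules \cite{B}. The stable Hom modules have finite length and are supported at
the singular points. Therefore $\mbox{End}(\cF)$ is the product of the
corresponding rings for the completed stalks of $\cF$ at these points.

Let $A$ be the ring in $(4.2b)$, and put $I = (v_1,v_2)$ and $J = (u_1,u_2)$. The
completed stalk of $\cF$ is $A/I$ or $A/I \oplus A/J$. In the stable category
these are the shifts of the maximal Cohen--Macaulay modules $I$ and $I \oplus J$.
Multiplication by $u_2/v_1$ is an isomorphism $I \cong J$. We have
$\mbox{End}_A(I) = A$, and the endomorphisms factoring through a free module form
the ideal $I \cdot I^{-1}$. It contains $I + J$, and it is proper since $I$ is
not principal. So the stable endomorphism ring of $I$ is $k$.

Thus $\mbox{Aut}(\cF)$ is a product of groups $GL_1(k)$ and $GL_2(k)$, in which
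the diagonal entries are indexed by $B$. Given non-zero scalars $c_x$ for $x \in
B$, choose a rational function $f$ on $\Gamma$, non-zero on each component, with
$f(x) = c_x$. Let $D$ be its divisor of poles. Let $s,t : \nu_*\cH(-\pi^*D)
\rightarrow \cF$ be the inclusion and multiplication by $\pi^*f$. Then $ts^{-1}$
is the diagonal automorphism with entries $c_x$, and its index is in $K_G$ by
\eqref{eq3}. Since $GL_2(k)$ is generated by diagonal matrices and commutators,
every index is in $K_G$.

\head{Corollary 5.2.} {\em Every line bundle on $\Gamma$ has class in $K_G$.}

\pf For $x \in \Gamma - B$ we have $[k(x)] = [\cO_{F_x}] - [\cO_{F_x}(-1)] \equiv
0$. Every divisor on $\Gamma$ is linearly equivalent to one disjoint from $B$. So
all line bundles on $\Gamma$ have the same class modulo $K_G$, and it is enough
to treat one of them.

Let $\cG \subseteq \nu_*\cO_{\tilde S}$ be the subsheaf of functions that take
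the same value at the two points over each node of $\bar\Gamma$. Let $E$ be the
reduced divisor on $\Gamma$ formed by the points $x$ for which $F_x$ passes
through a node of $\bar\Gamma$. There are exact sequences
\[
\begin{array}{ccccccccc}
0 & \rightarrow & \nu_*\cO(-\Gamma_{\infty}) & \rightarrow & \cG & \rightarrow &
\cO_{\bar\Gamma} & \rightarrow & 0, \\[2pt]
0 & \rightarrow & \nu_*\cO(-\pi^*E) & \rightarrow & \cG & \rightarrow &
\bigoplus_y \cO_{Q_y} & \rightarrow & 0, \\[2pt]
0 & \rightarrow & \nu_*\cO(-\pi^*E - \Gamma_0) & \rightarrow & \nu_*\cO(-\pi^*E)
& \rightarrow & \cO_{\Gamma}(-E) & \rightarrow & 0.
\end{array}
\]
The curves $\bar\Gamma$ and $Q_y$ are plane curves, hence AG. By $(4.2c)$ their
structure sheaves are perfect, with classes in $K_G$. The sheaf
$\cO_{\Gamma}(-E)$ is perfect because $\Gamma \subseteq \Xreg$.

Choose effective divisors $D_1,D_2$ on $\Gamma$, disjoint from $B$, such that
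\[
\Gamma_{\infty} + \pi^*D_1 \sim \Gamma_0 + \pi^*(E + D_2),
\]
and let $\cH$ be the inverse of the line bundle of this class. The two divisors
give two injections $\nu_*\cH \rightarrow \cG$. By \eqref{eq3} and the sequences
above, both cokernels are perfect. The class of the first is in $K_G$, and that
of the second is congruent to $[\cO_{\Gamma}(-E)]$. Now apply $(5.1)$.

\section{The main theorem}

\noindent{\bf Theorem 6.1.} {\em For nonsingular curves $C,C'$ in $\PP^N$, $N \ge
3$, the following conditions are equivalent:}
\begin{itemize}
\item[(i)] {\em The Rao modules $M_C$ and $M_{C'}$ are isomorphic up to shift.}
\item[(ii)] {\em $C$ and $C'$ are in the same even $G$-liaison class.}
\item[(iii)] {\em There is a chain of curves $C = C_0,C_1,\dots,C_{2m} = C'$,
with $C_i$ nonsingular and irreducible for $0 < i < 2m$, such that consecutive
curves meet transversally and their union is {\em AG}.}
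\end{itemize}

\noindent{\em Proof.} The implications (iii) $\Rightarrow$ (ii) $\Rightarrow$ (i)
are standard \cite[\S5.3]{M}, so assume (i). By $(1.3)$ each of $C,C'$ is
nonsingularly linked to an irreducible curve, and these two curves again satisfy
(i). So we may suppose that $C,C'$ are irreducible and distinct, and we must show
$C \approx C'$. If $N = 3$, take $X = \PP^3$. Any line is a grid and $K_G =
K(X)$, so $(3.5)$ gives the result.

Let $N \ge 4$. By $(1.3)$ we can put $C'$ on a nonsingular complete intersection
surface not containing $C$, and link it there nonsingularly to an irreducible
curve $D$ disjoint from $C$. Apply \S4 to the nonsingular curve $\Gamma = C \cup
D$. We get a complete intersection threefold $X$ with a grid and with finitely
many singular points, none of them on $\Gamma$.

Using $(1.3)$ once more, link $D$ nonsingularly to an irreducible curve $C''
\subseteq \Xreg$ by a complete intersection $Y$ in $X$. Then $C'' \approx C'$, so
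$M_{C''}$ is a shift of $M_C$. Take resolutions
\[
0 \rightarrow \cL \rightarrow \cN \rightarrow \cI_C(h) \rightarrow 0, \qquad
0 \rightarrow \cL'' \rightarrow \cN'' \rightarrow \cI_{C''} \rightarrow 0
\]
with $\cN,\cN''$ admissible, choosing $h$ so that $H^1_*(\cN) \cong
H^1_*(\cN'')$. Then $[\cN] \equiv -[\cO_C(h)]$ and $[\cN''] \equiv -[\cO_{C''}]$.
If $\Delta$ is the divisor $D \cap C''$ on $D$, we have
\[
0 \rightarrow \cO_D(-\Delta) \rightarrow \cO_Y \rightarrow \cO_{C''} \rightarrow
0,
\]
and $[\cO_Y] \equiv 0$. Therefore
\[
[\cN''] - [\cN] \equiv [\cO_D(-\Delta)] + [\cO_C(h)].
\]
The right-hand side is the class of a line bundle on $\Gamma$, so it lies in
$K_G$ by $(5.2)$. By $(3.5)$ we have $\cN \approx \cN''$. Hence $C \approx C''
\approx C'$.

\head{Corollary 6.2.} {\em The map $C \mapsto M_C$ gives a one-to-one
correspondence between irreducible nonsingular curves in $\PP^N$, up to
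$\approx$, and graded $k[x_0,\dots,x_N]$-modules of finite length, up to
isomorphism and shift.}

\pf It is injective by $(6.1)$. Given $M$, choose a nonsingular complete
intersection threefold whose equations annihilate $M$, and take a curve belonging
to $\cN_0 \oplus \cO^2$, with $\cN_0$ as in the proof of $(3.5)$.

\head{Corollary 6.3.} {\em Every nonsingular {\em ACM} curve in $\PP^N$ is joined
to a line by a chain of nonsingular links.}

\section{Varieties of higher dimension}

In contrast with $(6.3)$, we have the following result. A variety is an integral
scheme.

\head{Theorem 7.1.} {\em Let $V_1,V_2 \subseteq \PP^N$ be $G$-linked varieties of
dimension $n$ and codimension $c$, with $n \ge 4$ and $n > c$. If $V_1$ is a
complete intersection and $V_2$ is locally Gorenstein, then $V_2$ is a complete
intersection.}

\pf We may assume $V_1 \ne V_2$. If $I_1 = (f_1,\dots,f_c)$ and $I_2$ are the
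homogeneous ideals, the linking scheme $Y$ then has ideal $I_1 \cap I_2$. The
variety $V_2$ is ACM, and $I_2/I_Y$ and $I_1/I_Y$ are shifts of the canonical
modules of $V_1$ and $V_2$ respectively \cite[\S5.2]{M}.

The first of these modules is cyclic, so $I_2 = I_Y + (F)$ for a form $F \notin
I_1$. Hence $D = V_1 \cap V_2$ is the complete intersection with ideal
$(f_1,\dots,f_c,F)$. The second module gives the ideal sheaf of $D$ in $V_2$.
Since $V_2$ is locally Gorenstein, $D$ is a Cartier divisor on $V_2$.

The Picard group of a complete intersection scheme of dimension $\ge 3$ is
generated by $\cO(1)$ \cite[XII, 3.7]{G}. So the conormal sheaf of $D$ in $V_2$
is $\cO_D(-e)$ for some $e$. It is generated by the images $a_i \in
H^0(\cO_D(\deg f_i - e))$ of the $f_i$. Thus $a_1,\dots,a_c$ are forms with no
common zero on $D$. As $\dim D \ge c$, one of them, say $a_1$, is a non-zero
constant. So $f_1$ defines $D$ on $V_2$ in a neighborhood of $D$.

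The ring $k[x_0,\dots,x_N]/(I_2 + (f_1))$ is Cohen--Macaulay of dimension $n$.
Hence $I_2 + (f_1)$ is saturated and defines a connected scheme, which must be
$D$. Since $f_1$ is a non-zerodivisor modulo $I_2$, we get $I_2/f_1I_2 \cong
I_D/(f_1)$. The latter is generated by the $c$ elements $f_2,\dots,f_c,F$. By
Nakayama's lemma, $I_2$ is generated by $c$ elements.

\head{Corollary 7.2.} {\em For every $c \ge 3$ there is a nonsingular glicci
variety of codimension $c$ that cannot be $G$-linked to a complete intersection
through nonsingular varieties, or even through locally Gorenstein varieties.}

\pf The Segre variety $\PP^1 \times \PP^c \subseteq \PP^{2c+1}$ has codimension
$c$ and dimension $c+1$, and is not a complete intersection. It is standard
determinantal, hence glicci \cite[3.6]{KMMNP}. If such a chain existed, applying
$(7.1)$ along it would give a contradiction.

\head{Remark 7.3.} The same argument applies to the Grassmannian of lines in
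$\PP^4$, which is AG of dimension $6$ in $\PP^9$. So the theorem that AG schemes
are glicci \cite[7.1]{CDH} has no nonsingular version valid in all dimensions.

Some bound on $c$ is needed in $(7.1)$. Let $D \subseteq \PP^n$ be a nonsingular
hypersurface of degree $n \ge 4$. On $\PP^1 \times \PP^n \subseteq \PP^{2n+1}$,
the union of $\PP^1 \times D$ with a fiber $\PP^n$ is a divisor of class $-K-H$,
hence AG \cite[5.2, 5.4]{KMMNP}. Here $c = n+1$, and a linear space is linked to
a nonsingular variety that is not a complete intersection.

\head{Remark 7.4.} We do not know whether $(6.3)$ holds for surfaces or
threefolds. Our construction uses dimension one in an essential way. In higher
dimension the singular locus of $X$ on the ruled variety $S$ has positive
dimension, and meets the variety one is trying to link.

\end{document}
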